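\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Msg}{\operatorname{Msg}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\er}{\mathrm{er}}

\begin{document}

\begin{center}
{\bf\LARGE Sampling random graph colorings in polynomial time,\\[4pt] almost up to the shattering threshold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a polynomial-time algorithm that generates a nearly uniform proper $q$-coloring of the random graph $G(n,d/n)$, for all fixed $q$ and $d$ with $d\le(q-1)(\log q-2\log\log q-12)$. Earlier samplers require $d<q$, and it has been open whether sampling stays tractable at the densities, larger by a factor of $\log q$, at which a coloring can be found efficiently. Our bound agrees to first order with the shattering threshold $q\log q$, past which no efficient algorithm is known to find even one coloring. The algorithm is an accept-reject scheme for a one-sided surrogate of the uniform measure. Its proposal colors the vertices one at a time using a cavity recursion, and we prove that this proposal is within constant Kullback--Leibler divergence of the posterior of the planted model.
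\end{abstract}

\section{Introduction}

Coloring the sparse random graph $G(n,d/n)$ is one of the oldest problems in the average-case analysis of algorithms. For large $q$, proper $q$-colorings exist up to $d=(2-o(1))q\log q$~\cite{AN05}, and greedy algorithms find one up to $d=(1-o(1))q\log q$~\cite{GM75,AM97}. No efficient algorithm is known to do better by a constant factor. The usual explanation is geometric: at $d=(1+o(1))q\log q$, the set of colorings shatters into exponentially many distant clusters~\cite{AC08}.

Much less is known about generating a \emph{uniformly random} coloring. Below the shattering threshold, the color of a vertex is nearly independent of a typical coloring of the distant vertices~\cite{Sly09,MRT11}, which suggests that sampling should be feasible throughout this range. Rigorous samplers, however, stop at the tree uniqueness threshold $d\approx q$. Above it, a worst-case coloring of the distant vertices can force the color of the root. On worst-case graphs, this threshold is a real barrier: approximate counting is NP-hard for even $q$ below the maximum degree~\cite{GSV15}.

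In this paper, we close the gap of order $\log q$ between sampling and search on random graphs. In terms of the number of colors, we show that $q=(1+o(1))d/\log d$ colors suffice for polynomial-time sampling, with total variation error tending to zero.

\subsection{Related work}

Dyer, Flaxman, Frieze and Vigoda~\cite{DFFV06} sampled colorings of $G(n,d/n)$ with a number of colors growing slowly in $n$, and Mossel and Sly~\cite{MS10} showed that a constant depending on $d$ is enough. Later results require $q\ge3d+O(1)$ for correlation decay methods~\cite{YZ16} and $q\ge1.77d$ for Glauber dynamics~\cite{EHSV18}. The largest range known to us is due to Efthymiou, whose edge-insertion sampler works for $q\ge(1+\epsilon)d$~\cite{Eft16} and, using contiguity with the planted model, for $q>d+1$~\cite{Eft22}. Uniqueness has been passed for some other models, such as the hard-core model on random regular graphs~\cite{CCCYZ25}. We know of no such result for colorings of $G(n,d/n)$.

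A related sampler appears in a paper on a different subject. Marchis, Klopp, Loh and Zadik~\cite{MKLZ26} sample a Gibbs distribution on community labelings in order to obtain a node-private estimator for the stochastic block model. They replace the likelihood by a surrogate that never exceeds it and needs to be tight only at the planted labeling. They then sample the surrogate's Gibbs law with a product proposal and an acceptance filter, truncated after a fixed number of trials. We follow them in using a proposal with a truncated acceptance filter, and our surrogate resembles theirs in being one-sided. Their proposal is centered at a single estimated labeling, which suits a Gibbs law that is concentrated near one point. The uniform law on colorings has entropy of order $n$, so we need a different proposal and a different surrogate.

\subsection{Contributions}

Our main result (Theorem~\ref{thm:main}) states that if
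\[
d\le(q-1)(\log q-2\log\log q-12),
\]
then, with high probability over $G\sim G(n,d/n)$, a polynomial-time algorithm samples within total variation distance $(\log n)^{-1/2}$ of the uniform law on proper $q$-colorings of $G$. For comparison, the reconstruction threshold on trees is $q(\log q+\log\log q+O(1))$~\cite{Sly09}.

In Section~\ref{sec:surrogate}, we define a one-sided surrogate that can be sampled exactly from any proposal. We show that it suffices for the proposal to have bounded Kullback--Leibler (KL) divergence from the planted posterior. In Sections~\ref{sec:sampling} and~\ref{sec:analysis}, we construct such a proposal (Theorem~\ref{thm:kl}). This requires estimating $n$ conditional marginals with \emph{total} divergence $O(1)$. The central step is an inequality that compares the true marginal of a vertex with its estimate, given arbitrary estimates on the graph with that vertex deleted. The inequality contracts the error on average, so no worst-case decay of correlations is needed. Its additive remainder telescopes as the vertices are colored. Section~\ref{sec:truncated} truncates the sampler and completes the proof.

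Several ingredients come from elsewhere. Assigning variables one at a time from estimated marginals is belief propagation guided decimation~\cite{MRS07}, and recursions on vertex-deleted graphs go back to~\cite{Wei06,GK12}. The telescoping bound is a form of the pinning lemma~\cite{Mon08,RT12,CKPZ18}. Our use of data processing follows the information-theoretic approach to non-reconstruction~\cite{EKPS00,PW20}. One global term of the recursion is estimated by multilevel Monte Carlo~\cite{Gil08}, nested as in multilevel Picard schemes~\cite{EHJK21}. The role of KL divergence in importance sampling is explained in~\cite{CD18}. For mean-field spin glasses, samplers have been analyzed through a planted model in~\cite{AMS22}, and a proposal with bounded KL divergence has been corrected by rejection in~\cite{DLSS26}.

\section{Background and problem setup}

This section introduces the two random graph models and the divergences used in the analysis. Further conventions are collected in Appendix~\ref{app:notation}.

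\subsection{Random graph colorings}

For a graph $G=([n],E)$ and $\sigma\in[q]^n$, let $w(\sigma)=1$ if $\sigma$ is a proper coloring of $G$, and $w(\sigma)=0$ otherwise. Let $Z:=\sum_\sigma w(\sigma)$. When $Z>0$, our target is $\mu_G:=w/Z$. We write $\Pp_\er$ for the law of $G(n,d/n)$. The following assumption is in force throughout.

\begin{assumption}\label{ass}
The integer $q\ge3$ and the real number $d>0$ are fixed, and
\[
c:=\frac{d}{q-1}\le\log q-2\log\log q-12 .
\]
\end{assumption}

In particular, $q>e^{17}$. We have not optimized the constant $12$. We use the parameters
\begin{equation}\label{eq:params}
D:=cq,\quad p:=\frac Dn,\quad p':=\frac p{1-p},\quad \Lambda:=e^{c+2},\quad z:=\frac q{10\log q},\quad \theta:=\frac\Lambda z\le\frac1{2000\log q},
\end{equation}
where the last inequality follows from Assumption~\ref{ass}.

\subsection{The planted model}

In the planted model $\Pp_\pl$, the colors $\sigma_1,\dots,\sigma_n$ are independent and uniform on $[q]$. Each pair with $\sigma_i\ne\sigma_j$ is then joined independently with probability $p$. This is a stochastic block model with no edges inside communities. We write $\pi_G$ for the posterior law of $\sigma$ given $G$. We will also use the planted model on fewer than $n$ vertices, always with the same value of $p$.

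The only result on random graphs that we import is the contiguity theorem of Banks, Moore, Neeman and Netrapalli. It applies to the symmetric block model with second eigenvalue $\lambda$ when $d\lambda^2<2\log(q-1)/(q-1)$, and here $\lambda=-1/(q-1)$. See~\cite{BCE17} for the corresponding theorem with a fixed number of edges.

\begin{lemma}[\cite{BMNN16}]\label{lem:contiguity}
Let $q\ge3$ and $d<2(q-1)\log(q-1)$. For every sequence of sets $\mathcal A_n$ of graphs on $[n]$, we have $\Pp_\pl(G\in\mathcal A_n)\to0$ if and only if $\Pp_\er(G\in\mathcal A_n)\to0$.
\end{lemma}

\subsection{Divergences}

For $x,y\ge0$, let $\phi(x,y):=x\log(x/y)-x+y$, with $\phi(0,y)=y$ and $\phi(x,0)=\infty$ for $x>0$. The KL divergence between laws on a finite set is $K(m,m'):=\sum_a\phi(m(a),m'(a))$. For laws on $[q]$, we also define
\[
\Delta(m,m'):=\sum_{a\in[q]}\phi\bigl(1-m(a),\,1-m'(a)\bigr),\qquad \Psi:=\Delta+\frac K{64\log q}.
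\]
The divergence $\Delta$ compares the probabilities that a vertex leaves each color available to its neighbors. Part (d) of the next lemma says that it is much smaller than $K$ when many colors are available. The proof is in Appendix~\ref{app:div}.

\begin{lemma}\label{lem:div}
Let $m,m'$ be laws on $[q]$. Let $x,y,y'\in[0,\infty)^q$ have positive sums $X,Y,Y'$, and put $\Phi:=\sum_a\phi(x_a,y_a)$.
\begin{enumerate}[label=(\alph*)]
\item We have $\frac12\|m-m'\|_2^2\le\Delta(m,m')\le qK(m,m')$. If $\|m'\|_\infty\le\frac12$, then $\Delta(m,m')\le2\|m-m'\|_2^2$.
\item If $e^{-s}y\le y'\le e^sy$ coordinatewise, then $\Psi(m,y'/Y')\le2\Psi(m,y/Y)+8qe^{2s}s^2$.
\item We have $X\cdot K(x/X,y/Y)\le\Phi$.
\item If $x,y\in[0,\Lambda]^q$ and $Y\ge z$, then $X\cdot\Delta(x/X,y/Y)\le24\theta\Phi$.
\end{enumerate}
\end{lemma}

\section{Surrogate weight}\label{sec:surrogate}

A \emph{proposal} is a law $Q_{G,\omega}$ on $[q]^n$ that depends on the graph and on an independent random seed $\omega$. Rejection sampling would normally require a number $W$ with $w\le WQ_{G,\omega}$ everywhere, which we cannot guarantee. Instead, we fix
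\begin{equation}\label{eq:W}
W:=\sqrt n\,\overline Z,\qquad
\overline Z:=\frac{q^n\,(d/n)^{|E|}\,(1-d/n)^{\binom n2-|E|}}{p^{|E|}\,(1-p)^{n^2(1-1/q)/2-|E|}},
\end{equation}
and lower the target wherever the envelope fails:
\[
\widetilde w(\sigma):=\Ee_\omega\min\{w(\sigma),\,WQ_{G,\omega}(\sigma)\}.
\]
A \emph{trial} draws a fresh seed $\omega$, draws $\sigma\sim Q_{G,\omega}$, and accepts $\sigma$ with probability
\begin{equation}\label{eq:accept}
\min\left\{1,\ \frac{w(\sigma)}{WQ_{G,\omega}(\sigma)}\right\}.
\end{equation}
For colorable $G$, let $\eta(G):=\Pp_{\sigma\sim\mu_G,\,\omega}\bigl(WQ_{G,\omega}(\sigma)<1\bigr)$. The next lemma is proved in Appendix~\ref{app:filter}.

\begin{lemma}[One-sided surrogate]\label{lem:filter}
Suppose $Z>0$ and $\eta(G)<1$. A trial is accepted with probability at least $(1-\eta(G))Z/W$. Given acceptance, its output has law $\widetilde\mu_G\propto\widetilde w$, and $\|\widetilde\mu_G-\mu_G\|_\TV\le\eta(G)$.
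\end{lemma}

To bound $\eta(G)$, it is enough to show that the proposal gives sufficient mass to the planted coloring. We prove the following statement in Appendix~\ref{app:transfer}.

\begin{lemma}[Tightness at the planted coloring]\label{lem:transfer}
Suppose $\Ee_\pl\Ee_\omega K(\pi_G,Q_{G,\omega})=O(1)$. Then, with probability $1-o(1)$ under $\Pp_\er$, we have $Z/W\ge n^{-4/5}$ and $\eta(G)\le\frac14(\log n)^{-1/2}$.
\end{lemma}

\section{Efficient sampling}\label{sec:sampling}

Our proposal (Algorithm~\ref{alg:proposal}) colors the vertices in order. We call the vertices that have already been colored \emph{pinned}. The marginal of the next vertex is estimated by Algorithm~\ref{alg:msg}, which deletes that vertex and recursively estimates marginals in the remaining graph. It uses an integer $S=S(q,d)$, to be chosen in Theorem~\ref{thm:kl}.

\begin{algorithm}[h]
\caption{Sequential proposal}\label{alg:proposal}
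\begin{algorithmic}[1]
\STATE Input a graph $G$ on $[n]$, and set $r_\star:=\lceil\log_2n\rceil$.
\FOR{$t=0,\dots,n-1$}
\STATE Compute $\nu_t:=\Msg(G,\sigma_{[t]},t+1,r_\star)$ and draw $\sigma_{t+1}\sim\nu_t$.
\ENDFOR
\STATE Return $\sigma$ and $Q_{G,\omega}(\sigma):=\prod_t\nu_t(\sigma_{t+1})$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[h]
\caption{Cavity message $\Msg(H,\sigma_P,v,r)$}\label{alg:msg}
\begin{algorithmic}[1]
\STATE If $v\in P$, return the point mass at $\sigma_v$. Otherwise, if $r=0$, return the uniform law on $[q]$.
\STATE Let $U$ be the vertex set of $H-v$, and let $N\subseteq U$ be the set of neighbors of $v$.
\STATE For $j\in U$ and $0\le\ell<r$, define $M_j^{(\ell)}:=\Msg(H-v,\sigma_P,j,\ell)$, with independent randomness for each pair $(j,\ell)$. Compute these only when they are first needed. Set $M_j^{(-1)}:=0$.
\STATE For $0\le\ell<r$, draw $S_\ell:=S\cdot4^{r-1-\ell}$ independent uniform vertices $J(\ell,i)\in U$. Obtain $\widehat f\in[0,1]^q$ by clipping each coordinate of
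\[
\frac{|U|}n\sum_{\ell=0}^{r-1}\frac1{S_\ell}\sum_{i=1}^{S_\ell}\Bigl(M^{(\ell)}_{J(\ell,i)}-M^{(\ell-1)}_{J(\ell,i)}\Bigr).
\]
\STATE For $a\in[q]$, set $\widehat y(a):=\min\Bigl\{\Lambda,\ e^{D\widehat f(a)}\prod_{j\in N}\bigl(1-M_j^{(r-1)}(a)\bigr)\Bigr\}$.
\STATE Return $\widehat y/\sum_a\widehat y(a)$, or the uniform law if $\widehat y=0$.
\end{algorithmic}
\end{algorithm}

The seed $\omega$ consists of the vertices $J(\ell,i)$ for every possible recursive call, whether or not the call is executed. A call is indexed by its sequence of deleted vertices and levels, so $\omega$ is independent of the graph and the colors.

The product in Step 5 is the usual belief propagation update. The factor $e^{D\widehat f(a)}$ accounts for the non-neighbors of $v$. The cap $\Lambda$ keeps inaccurate inputs from putting too much weight on one color.

\subsection{Deleting a vertex}\label{sec:delete}

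In the rest of this section, $(H,\sigma)$ is drawn from the planted model on between $n-r_\star$ and $n$ vertices. We fix a set $P$ of vertices, pinned to their planted colors, a vertex $v\notin P$, and a level $r\ge1$. Let $\nu:=\Msg(H,\sigma_P,v,r)$, and let $m_v$ be the law of $\sigma_v$ given $(H,\sigma_P)$.

Let $\cF$ be the $\sigma$-field generated by $H-v$, $\sigma_P$ and the seed. The messages $M_j:=M_j^{(r-1)}$ and the vector $\widehat f$ are $\cF$-measurable. Let $\gamma$ be the law of $\sigma_U$ given $\cF$, with marginals $m_j$ for $j\in U$, and let $\gamma^\circ:=\bigotimes_{j\in U}M_j$. For $\Gamma\in\{K,\Delta,\Psi\}$, put
\[
\overline\Gamma:=\frac1n\sum_{j\in U}\Gamma(m_j,M_j).
\]
Let $R\subseteq U$ contain each vertex with probability $p$, independently of everything else, and let $\rho$ be its law. We measure the dependence between colors by
\[
T:=\Ee_R\,K\Bigl(\gamma_R,\ \bigotimes_{j\in R}m_j\Bigr),
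\]
where $\gamma_R$ is the marginal of $\gamma$ on $R$.

We may generate the neighborhood of $v$ as $N=\{j\in R:\sigma_j\ne\sigma_v\}$. It follows that $\Pp(N=A\mid\cF,\sigma_v=a)=\rho(A)L(a,A)$, where
\begin{equation}\label{eq:L}
L(a,A):=\Ee_{\tau\sim\gamma}\bigl[\ind\{a\notin\tau(A)\}\,(1-p)^{-n_a(\tau)}\bigr]
\end{equation}
and $n_a(\tau)$ is the number of vertices of color $a$. Replacing $\gamma$ by $\gamma^\circ$ in~\eqref{eq:L} gives
\begin{equation}\label{eq:Lcirc}
L^\circ(a,A):=\prod_{j\in A}\bigl(1-M_j(a)\bigr)\prod_{j\in U\setminus A}\bigl(1+p'M_j(a)\bigr).
\end{equation}
Let $\Phi^\circ(A):=\sum_a\phi\bigl(L(a,A),L^\circ(a,A)\bigr)$. The next lemma bounds this discrepancy both overall and on a rare family of neighborhoods. It is proved in Appendix~\ref{app:compare}.

\begin{lemma}\label{lem:compare}
Condition on $\cF$. We have
\begin{equation}\label{eq:global}
\frac1q\sum_{A\subseteq U}\rho(A)\Phi^\circ(A)\le T+2c\,\overline\Delta.
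\end{equation}
If $\cB$ is an increasing family of subsets of $U$, then
\begin{equation}\label{eq:local}
\frac1q\sum_{A\in\cB}\rho(A)\Phi^\circ(A)\le T+D\,\overline K\,\max_{j\in U}\Pp_R\bigl(R\cup\{j\}\in\cB\bigr).
\end{equation}
\end{lemma}

\subsection{Contraction of the error}

Inequality~\eqref{eq:global} loses a factor of order $c$, so by itself it is useful only when $d=O(q)$. We regain this factor from Lemma~\ref{lem:div}(d). Define
\[
y(a,A):=\min\{\Lambda,L^\circ(a,A)\},\qquad Y(A):=\sum_ay(a,A),\qquad \cB:=\{A\subseteq U:Y(A)<z\}.
\]
Below density $q\log q$, a random neighborhood leaves many colors available, no matter how inaccurate the incoming messages are. This is the content of the next lemma, proved in Appendix~\ref{app:available}.

\begin{lemma}[Many colors remain available]\label{lem:available}
For any laws $(M_j)_{j\in U}$ on $[q]$, the family $\cB$ is increasing, and $\Pp_R(R\cup\{j\}\in\cB)\le2e^{-1/\theta}$ for every $j\in U$.
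\end{lemma}

Let $f:=\frac1n\sum_{j\in U}M_j$ be the vector estimated by $\widehat f$. In Appendix~\ref{app:contract}, we combine the last two lemmas to obtain our main inequality.

\begin{lemma}[One-step contraction]\label{lem:contract}
There is a constant $C=C(q,d)$, independent of $S$, such that
\[
\Ee\,\Psi(m_v,\nu)\le\frac18\,\Ee\,\overline\Psi+C\Bigl(\Ee\,T+\Ee\|\widehat f-f\|_2^2+\frac1n\Bigr).
\]
\end{lemma}

Computing $f$ exactly would take about $n$ recursive calls at every step, and hence quasi-polynomial time. Step 4 avoids this by taking many samples of the cheap messages and few samples of the expensive corrections. Its error is bounded in Appendix~\ref{app:multi}.

\begin{lemma}\label{lem:multi}
Let $\overline\Psi^{(\ell)}:=\frac1n\sum_{j\in U}\Psi(m_j,M_j^{(\ell)})$. Then
\[
\Ee\|\widehat f-f\|_2^2\le\frac{20}S\Bigl(4^{-r}+\sum_{\ell=0}^{r-1}4^{-(r-1-\ell)}\,\Ee\,\overline\Psi^{(\ell)}\Bigr).
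\]
\end{lemma}

\begin{remark}
Lemma~\ref{lem:contract} does not use the local tree structure of the graph. It uses only that the incoming messages are computed without looking at the edges of $v$. We may therefore iterate it to depth $\log_2n$, well past the radius at which neighborhoods contain many cycles.
\end{remark}

\section{Analysis of random graphs}\label{sec:analysis}

\subsection{Accuracy of the proposal}

We do not bound the remainder $T$ for any particular number of pinned vertices. We need only its sum over all stages of Algorithm~\ref{alg:proposal}. Write $T(n',t)$ for the value of $\Ee\,T$ when $|U|=n'$ and $|P|=t$. The following pinning bound is proved in Appendix~\ref{app:pin}.

\begin{lemma}\label{lem:pin}
For every $n'\le n$, we have $\sum_{t=0}^{n'}T(n',t)\le(D^2+D)\log q$.
\end{lemma}

Summing Lemma~\ref{lem:contract} over $t$ and iterating gives the main result of this section. Its proof is in Appendix~\ref{app:kl}.

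\begin{theorem}[Bounded divergence]\label{thm:kl}
Under Assumption~\ref{ass}, there are constants $S$ and $C$, depending only on $q$ and $d$, such that for all large $n$ the proposal of Algorithm~\ref{alg:proposal} satisfies
\[
\Ee_\pl\,\Ee_\omega\,K(\pi_G,Q_{G,\omega})\le C.
\]
\end{theorem}

\subsection{Expected runtime}

Fix $S$ as in Theorem~\ref{thm:kl}, and let $B:=8+d+4S$. The next bound is proved in Appendix~\ref{app:time}.

\begin{lemma}\label{lem:time}
For $G\sim G(n,d/n)$, the expected number of calls to $\Msg$ in one run of Algorithm~\ref{alg:proposal}, including recursive calls, is at most $nB^{r_\star}\le Bn^{1+\log_2B}$.
\end{lemma}

\section{Truncated rejection sampler}\label{sec:truncated}

To make the runtime polynomial on every input, we limit both the number of trials and the number of recursive calls.

\begin{algorithm}[h]
\caption{Main algorithm}\label{alg:main}
\begin{algorithmic}[1]
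\STATE Input a graph $G$ on $[n]$. Stop and report failure if more than $n^3B^{r_\star}$ calls to $\Msg$ are ever made.
\FOR{$i=1,\dots,n$}
\STATE Run Algorithm~\ref{alg:proposal} with a fresh seed, obtaining $\sigma$ and $Q_{G,\omega}(\sigma)$.
\STATE With probability~\eqref{eq:accept}, return $\sigma$.
\ENDFOR
\STATE Report failure.
\end{algorithmic}
\end{algorithm}

Let $\widehat\mu_G$ be the output law of Algorithm~\ref{alg:main}, with failure treated as an extra outcome. We can now state our main result, which is proved in Appendix~\ref{app:main}.

\begin{theorem}[Sampling guarantee]\label{thm:main}
Fix $q\ge3$ and $0<d\le(q-1)(\log q-2\log\log q-12)$. Algorithm~\ref{alg:main} has the following properties:
\begin{enumerate}[label=(\roman*)]
\item On every input graph, it stops within $n^{C}$ steps, where $C=C(q,d)$, and any coloring it returns is proper.
\item With probability $1-o(1)$ over $G\sim G(n,d/n)$, the graph is $q$-colorable and
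\[
\|\widehat\mu_G-\mu_G\|_\TV\le(\log n)^{-1/2}.
\]
\end{enumerate}
In particular, for each $\epsilon>0$ and all sufficiently large $d$, these conclusions hold for every fixed $q\ge(1+\epsilon)d/\log d$.
\end{theorem}

\section{Discussion}

We have shown that colorings of $G(n,d/n)$ can be sampled efficiently up to $d=(1-o(1))q\log q$. Improving the leading constant would give, in particular, an efficient algorithm for finding a coloring in the shattered phase. We do not prove that this is impossible.

Our result has three limitations. The total variation error decays only logarithmically, whereas the samplers of~\cite{Eft16,Eft22} achieve an inverse polynomial error in their smaller range. The exponent in the runtime depends on $q$ and $d$. Finally, the theorem applies only to large $q$, and its second-order term differs from that of the reconstruction threshold. It would be interesting to remove these limitations, and to decide whether Glauber dynamics from a suitable initial coloring succeeds in the same range.

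\section{AI declaration}

This paper, including its proofs, was written by Claude, an AI system. It has not been checked by a human referee or by a proof assistant.

\appendix

\section{Notation}\label{app:notation}

Logarithms are natural unless a base is shown, and $[n]=\{1,\dots,n\}$. For a coloring $\tau$ and a vertex set $A$, we write $\tau_A$ for its restriction to $A$ and $\tau(A)$ for the set of colors used on $A$. A family of sets is increasing if it is closed under taking supersets. Shannon entropy is denoted by $\mathsf H$.

The symbols $C,C_1,C_2,\dots$ and $O(\cdot)$ denote constants depending only on $q$ and $d$, and $C$ may change from line to line. Constants in the proof of Lemma~\ref{lem:contract} do not depend on $S$. We always take $n$ large in terms of $q$ and $d$. In particular, $p'\le\min\{2p,1/2\}$. Runtimes count real arithmetic operations, exponentials, logarithms and uniform random draws at unit cost.

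\section{Proof of Lemma~\ref{lem:div}}\label{app:div}

The function $\phi$ is nonnegative, jointly convex and homogeneous of degree one. It is therefore subadditive: $\phi(\sum_iu_i,\sum_iu_i')\le\sum_i\phi(u_i,u_i')$. We also have
\begin{equation}\label{eq:quad}
\frac{(u-u')^2}{2\max\{u,u'\}}\le\phi(u,u')\le\frac{(u-u')^2}{u'}.
\end{equation}
The lower bound is Taylor's theorem in the first argument, where the second derivative is $1/u$. The upper bound follows from $\log(u/u')\le u/u'-1$.

\emph{(a)} The two comparisons with $\|m-m'\|_2^2$ follow from~\eqref{eq:quad}. By subadditivity, the term of $\Delta$ indexed by $a$ is at most $\sum_{b\ne a}\phi(m(b),m'(b))\le K(m,m')$.

\emph{(b)} For $u,u'\in[0,1]$ and real $h$, inequality~\eqref{eq:quad} gives
\begin{align*}
\phi(u,u'e^h)&=\phi(u,u')+(u'-u)h+u'(e^h-1-h)\\
&\le\phi(u,u')+\tfrac12(u-u')^2+\tfrac12h^2+\tfrac12e^{|h|}h^2\le2\phi(u,u')+e^{|h|}h^2.
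\end{align*}
Passing from $y$ to $y'$ changes both $y_a/Y$ and $1-y_a/Y=\sum_{b\ne a}y_b/Y$ by factors in $[e^{-2s},e^{2s}]$. Summing over $a$, each $\Gamma\in\{K,\Delta\}$ satisfies $\Gamma(m,y'/Y')\le2\Gamma(m,y/Y)+4qe^{2s}s^2$.

\emph{(c)} Expanding the definition gives the identity
\begin{equation}\label{eq:split}
\Phi=X\cdot K(x/X,y/Y)+\phi(X,Y).
\end{equation}

\emph{(d)} Put $m=x/X$ and $m'=y/Y$. Since $\|m'\|_\infty\le\theta\le1/2$, part (a) reduces the claim to $X\|m-m'\|_2^2\le12\theta\Phi$.

If $X\ge Y/2$, then all entries of $m$ and $m'$ are at most $2\theta$. By~\eqref{eq:quad} and part (c), we get $X\|m-m'\|_2^2\le4\theta XK(m,m')\le4\theta\Phi$.

If $X<Y/2$, then
\[
X\|m-m'\|_2^2\le X\bigl(\|m\|_2^2+\|m'\|_2^2\bigr)\le X\Bigl(\frac\Lambda X+\frac\Lambda Y\Bigr)\le\frac32\Lambda.
\]
On the other hand, \eqref{eq:split} and~\eqref{eq:quad} give $\Phi\ge\phi(X,Y)\ge Y/8\ge z/8$. Thus $\frac32\Lambda\le12\theta\Phi$. \qed

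\section{Proofs for Section~\ref{sec:surrogate}}

\subsection{Proof of Lemma~\ref{lem:filter}}\label{app:filter}

The probability that a trial proposes and accepts a given $\sigma$ is $\Ee_\omega\min\{Q_{G,\omega}(\sigma),w(\sigma)/W\}=\widetilde w(\sigma)/W$. Let $\widetilde Z:=\sum_\sigma\widetilde w(\sigma)$. For proper $\sigma$, we have $\Pp_\omega(WQ_{G,\omega}(\sigma)\ge1)\le\widetilde w(\sigma)\le1$, and $\widetilde w$ vanishes elsewhere. Hence $(1-\eta(G))Z\le\widetilde Z\le Z$, which gives the acceptance probability. Both $\mu_G$ and $\widetilde\mu_G=\widetilde w/\widetilde Z$ dominate the measure $\widetilde w/Z$, whose mass is at least $1-\eta(G)$. This gives the total variation bound. \qed

\subsection{Proof of Lemma~\ref{lem:transfer}}\label{app:transfer}

Let $V(\sigma):=\sum_a(n_a(\sigma)-n/q)^2$. The number of bichromatic pairs under $\sigma$ is $n^2(1-1/q)/2-V(\sigma)/2$. Put $g(\sigma):=(1-p)^{-V(\sigma)/2}\ge1$ and $Z_g:=\sum_\sigma w(\sigma)g(\sigma)$. By the definitions of the planted model and of $\overline Z$,
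\[
\pi_G(\sigma)=\frac{w(\sigma)g(\sigma)}{Z_g},\qquad\frac{\Pp_\pl(G)}{\Pp_\er(G)}=\frac{Z_g}{\overline Z}.
\]
We claim that, with probability $1-o(1)$ under $\Pp_\pl$, the graph is colorable and satisfies
\begin{equation}\label{eq:events}
\Ee_\omega K(\pi_G,Q_{G,\omega})\le(\log n)^{1/8},\qquad \frac{Z_g}Z\le(\log n)^{1/4},\qquad\frac{Z_g}{\overline Z}\ge n^{-1/4}.
\end{equation}
The first inequality follows from the hypothesis and Markov's inequality. For the second, $Z/Z_g=\Ee_{\pi_G}[1/g]$, so Jensen's inequality gives $0\le\log(Z_g/Z)\le\frac{p'}2\Ee_{\pi_G}V$. The right side has planted expectation at most $p'n/2\le D$, and Markov's inequality applies again. The third fails with planted probability $\Ee_\er\bigl[(Z_g/\overline Z)\ind\{Z_g/\overline Z<n^{-1/4}\}\bigr]\le n^{-1/4}$.

These are properties of $G$ alone. By Lemma~\ref{lem:contiguity}, they also hold with probability $1-o(1)$ under $\Pp_\er$. So does the bound $Z_g/\overline Z\le n^{1/4}$, because $\Ee_\er[Z_g/\overline Z]=1$. Fix a graph with all these properties. Then
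\[
\frac ZW\ge(\log n)^{-1/4}n^{-3/4}\ge n^{-4/5}.
\]
Moreover, $W\ge n^{1/4}Z_g$. If $\sigma$ is proper and $WQ_{G,\omega}(\sigma)<1$, it follows that $\pi_G(\sigma)/Q_{G,\omega}(\sigma)>n^{1/4}$. For any laws $\pi$ and $Q$, the negative part of $\log(\pi/Q)$ has $\pi$-expectation at most $1$, so its positive part has expectation at most $K(\pi,Q)+1$. Since $\mu_G\le(Z_g/Z)\pi_G$, Markov's inequality and~\eqref{eq:events} give
\[
\eta(G)\le(\log n)^{1/4}\cdot\frac{(\log n)^{1/8}+1}{\frac14\log n}\le8(\log n)^{-5/8}.
\]
This is at most $\frac14(\log n)^{-1/2}$ for large $n$. \qed

\section{Proofs for Section~\ref{sec:sampling}}

\subsection{Proof of Lemma~\ref{lem:compare}}\label{app:compare}

For a color $a$, let $N_a(R,\tau):=\{j\in R:\tau_j\ne a\}$. Let $\kappa_a$, $\kappa_a'$ and $\kappa_a^\circ$ be the laws of this set when $\tau$ is independent of $R$ and has law $\gamma$, $\bigotimes_jm_j$ and $\gamma^\circ$, respectively. Then $\kappa_a(A)=\rho(A)L(a,A)$ and $\kappa^\circ_a(A)=\rho(A)L^\circ(a,A)$. By homogeneity,
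\begin{equation}\label{eq:hom}
\rho(A)\Phi^\circ(A)=\sum_a\phi\bigl(\kappa_a(A),\kappa_a^\circ(A)\bigr).
\end{equation}

\emph{Proof of~\eqref{eq:global}.} By~\eqref{eq:hom}, the left side equals $\frac1q\sum_aK(\kappa_a,\kappa_a^\circ)$. Put $u_j=1-m_j(a)$ and $u_j^\circ=1-M_j(a)$. The laws $\kappa_a'$ and $\kappa_a^\circ$ are products of Bernoulli laws with parameters $pu_j$ and $pu_j^\circ$, and $\kappa_a$ has the same one-dimensional marginals as $\kappa_a'$. Hence
\[
K(\kappa_a,\kappa_a^\circ)=K(\kappa_a,\kappa_a')+\sum_{j\in U}\Bigl[p\,\phi(u_j,u_j^\circ)+\phi(1-pu_j,1-pu_j^\circ)\Bigr].
\]
Since $N_a(R,\tau)$ is a function of $(R,\tau_R)$, data processing gives $K(\kappa_a,\kappa_a')\le T$. By~\eqref{eq:quad},
\[
\phi(1-pu_j,1-pu_j^\circ)\le\frac{p^2(u_j-u_j^\circ)^2}{1-p}\le2pp'\phi(u_j,u_j^\circ)\le p\,\phi(u_j,u_j^\circ).
\]
Averaging over $a$ gives the bound $T+(2pn/q)\overline\Delta=T+2c\overline\Delta$.

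\emph{Proof of~\eqref{eq:local}.} For a fixed set $R$, let $\kappa_{a,R}$ and $\kappa^\circ_{a,R}$ be the laws of $N_a(R,\tau)$ under $\gamma$ and $\gamma^\circ$. They are supported on subsets of $R$. If $A\in\cB$ and $A\subseteq R$, then $R\in\cB$. Subadditivity, nonnegativity of $\phi$, and data processing therefore give
\begin{align*}
\sum_{A\in\cB}\phi\bigl(\kappa_a(A),\kappa_a^\circ(A)\bigr)
&\le\sum_{A\in\cB}\sum_{R\supseteq A}\rho(R)\,\phi\bigl(\kappa_{a,R}(A),\kappa^\circ_{a,R}(A)\bigr)\\
&\le\sum_{R\in\cB}\rho(R)\,K(\kappa_{a,R},\kappa^\circ_{a,R})\le\sum_{R\in\cB}\rho(R)\,K(\gamma_R,\gamma_R^\circ).
\end{align*}
Because $\gamma^\circ$ is a product law,
\[
K(\gamma_R,\gamma_R^\circ)=K\Bigl(\gamma_R,\bigotimes_{j\in R}m_j\Bigr)+\sum_{j\in R}K(m_j,M_j).
\]
The first term contributes at most $T$. For the second, we use $\Pp_R(j\in R,\,R\in\cB)=p\,\Pp_R(R\cup\{j\}\in\cB)$ and $pn=D$. Averaging over $a$ and applying~\eqref{eq:hom} completes the proof. \qed

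\subsection{Proof of Lemma~\ref{lem:available}}\label{app:available}

By~\eqref{eq:Lcirc}, adding a vertex to $A$ cannot increase $L^\circ(a,A)$. Hence $\cB$ is increasing.

Call a color $a$ \emph{light} if $\sum_jM_j(a)\le\frac nq\bigl(1+\frac1{\log q}\bigr)$. These sums add up to $|U|\le n$, so the number $k$ of light colors is at least $q/(1+\log q)$. In particular, $k-1\ge4z$. For a light color,
\begin{equation}\label{eq:light}
p'\sum_jM_j(a)\le\frac{c+1}{1-p}\le c+\frac32.
\end{equation}
By~\eqref{eq:Lcirc}, we then have $L^\circ(a,A)\le\Lambda$, so the cap has no effect on light colors. Using the representation~\eqref{eq:L} with $\gamma^\circ$ in place of $\gamma$, we obtain
\begin{equation}\label{eq:Ylower}
Y(R\cup\{j\})\ge\Ee_{\tau\sim\gamma^\circ}\sum_{a\text{ light},\ a\ne\tau_j}\xi_a,\qquad \xi_a:=\ind\{a\notin\tau(R)\}\,(1-p)^{-n_a(\tau)}.
\end{equation}

Call $\tau$ \emph{regular} if $p'n_a(\tau)\le c+2$ for every light $a$. Under $\gamma^\circ$, the variable $p'n_a(\tau)$ has mean bounded by~\eqref{eq:light} and variance at most $(p')^2n=O(1/n)$. By Chebyshev's inequality, $\tau$ is regular with probability $1-O(1/n)$, uniformly in the messages.

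Fix a regular $\tau$. The color classes are disjoint, so the $\xi_a$ are independent functions of $R$. For light $a$, the variable $\xi_a$ has mean $1$ and takes values in $[0,\Lambda]$, since $(1-p)^{-1}\le e^{p'}$. The inequality $e^{-u}\le1-u/2$ on $[0,1]$ gives $\Ee_Re^{-\xi_a/\Lambda}\le e^{-1/(2\Lambda)}$. Applying Jensen's inequality to~\eqref{eq:Ylower}, we find
\[
\Ee_R\exp\{-Y(R\cup\{j\})/\Lambda\}\le e^{-(k-1)/(2\Lambda)}+O(1/n)\le e^{-2/\theta}+O(1/n).
\]
By Markov's inequality, $\Pp_R(Y(R\cup\{j\})<z)\le e^{-1/\theta}+O(1/n)$. This is at most $2e^{-1/\theta}$ for large $n$. \qed

\subsection{Proof of Lemma~\ref{lem:contract}}\label{app:contract}

We first analyze the ideal message $\nu^\circ:=y(\cdot,N)/Y(N)$, which we take to be uniform if $Y(N)=0$. Let $X(A):=\sum_aL(a,A)$ and $\Phi(A):=\sum_a\phi(L(a,A),y(a,A))$. Given $\cF$, the color $\sigma_v$ is uniform and independent of $\sigma_U$. By Bayes' rule,
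\begin{equation}\label{eq:bayes}
\Pp(N=A\mid\cF)=\frac{\rho(A)X(A)}q,\qquad m_v=\frac{L(\cdot,N)}{X(N)}.
\end{equation}

\emph{Step 1: The effect of the cap.} Let $\cE\in\cF$ be the event that $\Ee[(1-p)^{-n_a(\sigma_U)}\mid\cF]\le\Lambda$ for all $a$. This conditional expectation is at most
\[
e^{c+1}+e^{2D}\,\Pp\bigl(p'n_a(\sigma_U)>c+1\mid\cF\bigr).
\]
The unconditional law of $n_a(\sigma_U)$ is $\operatorname{Bin}(|U|,1/q)$, so $\Pp(p'n_a(\sigma_U)>c+1)=O(1/n)$ by Chebyshev's inequality. Markov's inequality now gives $\Pp(\cE^c)=O(1/n)$.

On $\cE$, we have $L(a,A)\le\Lambda$ for all $a$ and $A$. Since $\phi(u,\cdot)$ is increasing on $[u,\infty)$, capping $L^\circ$ at $\Lambda$ cannot increase $\phi(L,L^\circ)$. Off $\cE$, a term affected by the cap equals $\phi(L,\Lambda)$, which is at most $C$ because $L\le e^{2D}$. Therefore
\begin{equation}\label{eq:cap}
\Phi(A)\le\Phi^\circ(A)+C\ind_{\cE^c}\qquad\text{for all }A\subseteq U.
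\end{equation}

\emph{Step 2: The KL divergence.} By~\eqref{eq:bayes} and Lemma~\ref{lem:div}(c), every $\cF$-measurable family $\mathcal A$ of subsets of $U$ satisfies
\[
\Ee\bigl[K(m_v,\nu^\circ)\ind\{N\in\mathcal A\}\mid\cF\bigr]\le\frac1q\sum_{A\in\mathcal A}\rho(A)\Phi(A).
\]
Here sets with $X(A)=0$ have probability zero, and sets with $Y(A)=0<X(A)$ have $\Phi(A)=\infty$, so neither needs separate treatment. We take $\mathcal A$ to be first the family of all sets, and then $\cB$. Using~\eqref{eq:cap} and Lemmas~\ref{lem:compare} and~\ref{lem:available}, we obtain
\begin{align}
\Ee\bigl[K(m_v,\nu^\circ)\mid\cF\bigr]&\le2c\,\overline\Delta+T+C\ind_{\cE^c},\label{eq:Kall}\\
\Ee\bigl[K(m_v,\nu^\circ)\ind\{N\in\cB\}\mid\cF\bigr]&\le2De^{-1/\theta}\,\overline K+T+C\ind_{\cE^c}.\label{eq:Kbad}
\end{align}

\emph{Step 3: The divergence $\Delta$.} On $\cE$, Lemma~\ref{lem:div}(d) applies to every $A\notin\cB$ with $X(A)>0$. Together with~\eqref{eq:bayes}, \eqref{eq:cap} and~\eqref{eq:global}, it gives
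\[
\Ee\bigl[\Delta(m_v,\nu^\circ)\ind\{N\notin\cB\}\mid\cF\bigr]\le24\theta\,\bigl(T+2c\overline\Delta\bigr)\qquad\text{on }\cE.
\]
Off $\cE$, the left side is at most $4$ by Lemma~\ref{lem:div}(a), since $\|\nu^\circ\|_\infty\le\theta$ whenever $N\notin\cB$. When $N\in\cB$, we use $\Delta\le qK$ and~\eqref{eq:Kbad}. Altogether,
\begin{equation}\label{eq:Dall}
\Ee\bigl[\Delta(m_v,\nu^\circ)\mid\cF\bigr]\le48\theta c\,\overline\Delta+2qDe^{-1/\theta}\,\overline K+C(T+\ind_{\cE^c}).
\end{equation}
By~\eqref{eq:params} and $c\le\log q$, we have
\[
48\theta c+\frac{2c}{64\log q}\le\frac{48}{2000}+\frac1{32}\le\frac1{16},\qquad 2qDe^{-1/\theta}\le2q^{-1998}\log q\le\frac1{16}\cdot\frac1{64\log q}.
\]
Combining~\eqref{eq:Kall} and~\eqref{eq:Dall} and taking expectations yields
\begin{equation}\label{eq:ideal}
\Ee\,\Psi(m_v,\nu^\circ)\le\frac1{16}\Ee\,\overline\Psi+C\Bigl(\Ee\,T+\frac1n\Bigr).
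\end{equation}

\emph{Step 4: The actual message.} Since $Df(a)=p\sum_{j\in U}M_j(a)$, we have
\[
\Bigl|\sum_{j\in U\setminus N}\log\bigl(1+p'M_j(a)\bigr)-Df(a)\Bigr|\le p|N|+n\Bigl(p'-p+\frac{(p')^2}2\Bigr)\le\frac{C(1+|N|)}n.
\]
Put $s:=D\|\widehat f-f\|_2+C(1+|N|)/n$. Before capping, the weights in Step 5 of Algorithm~\ref{alg:msg} are within a factor $e^{s}$ of $L^\circ(\cdot,N)$. Capping both at $\Lambda$ preserves this relation, so
\[
e^{-s}y(\cdot,N)\le\widehat y\le e^sy(\cdot,N).
\]
If both vectors vanish, then $\nu=\nu^\circ$. Otherwise we apply Lemma~\ref{lem:div}(b). We have $s\le C$ deterministically, because $f,\widehat f\in[0,1]^q$ and $|N|\le n$. Hence $\Psi(m_v,\nu)\le2\Psi(m_v,\nu^\circ)+Cs^2$. Finally, $\Ee|N|^2\le D^2+D$, so $\Ee s^2\le C\bigl(\Ee\|\widehat f-f\|_2^2+n^{-2}\bigr)$. The lemma follows from~\eqref{eq:ideal}. \qed

\subsection{Proof of Lemma~\ref{lem:multi}}\label{app:multi}

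Clipping cannot increase the error, since $f\in[0,1]^q$. Condition on all the messages $M_j^{(\ell)}$, which are independent of the vertices $J(\ell,i)$. The unclipped estimator is a sum of independent vectors, and its mean telescopes to $f$. Since $|U|\le n$, its mean squared error is at most
\[
\sum_{\ell=0}^{r-1}\frac1{S_\ell}\cdot\frac1n\sum_{j\in U}\bigl\|M_j^{(\ell)}-M_j^{(\ell-1)}\bigr\|_2^2.
\]
The term $\ell=0$ is at most $1/S_0=4\cdot4^{-r}/S$. For $\ell\ge1$, we compare both messages with $m_j$ and use Lemma~\ref{lem:div}(a). This bounds the average over $j$ by $4\overline\Psi^{(\ell)}+4\overline\Psi^{(\ell-1)}$. The total coefficient of $\overline\Psi^{(\ell)}$ is thus at most $4/S_\ell+16/S_\ell=20/S_\ell$. Taking expectations proves the lemma. \qed

\section{Proofs for Section~\ref{sec:analysis}}

\subsection{Proof of Lemma~\ref{lem:pin}}\label{app:pin}

Let $(H',\sigma)$ be drawn from the planted model on $[n']$. Put $h(t):=\mathsf H(\sigma_{t+1}\mid H',\sigma_{[t]})$ for $0\le t<n'$, and $h(t):=0$ for $t\ge n'$. The vertices are exchangeable and conditioning reduces entropy, so $h$ is nonincreasing. Also, $h(0)\le\log q$.

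Suppose that $t$ vertices are pinned, and that a fixed set $R$ contains $k$ unpinned vertices. The divergence of $\gamma_R$ from the product of its marginals is the sum of the marginal entropies minus the joint entropy. By exchangeability and the chain rule, its expectation is
\[
kh(t)-\sum_{i=0}^{k-1}h(t+i)\le|R|\,\bigl(h(t)-h(t+|R|)\bigr).
\]
The sum of the right side over $t\ge0$ telescopes to at most $|R|^2\log q$. Since $|R|\sim\operatorname{Bin}(n',p)$ for every $t$, we have $\Ee|R|^2\le D^2+D$, and the lemma follows. \qed

\subsection{Proof of Theorem~\ref{thm:kl}}\label{app:kl}

For $0\le t<n-k$, let $\psi(k,t,r)$ be the expectation of $\Psi(m_v,\Msg(H,\sigma_P,v,r))$ in the planted model on $n-k$ vertices, where $|P|=t$ and $v\notin P$. The model and the algorithm are invariant in law under relabeling the vertices, so this does not depend on the choice of $P$ and $v$. Set $\psi(k,n-k,r):=0$.

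In the setting of Section~\ref{sec:delete}, the graph $H-v$ follows the planted model on $n-k-1$ vertices, and pinned vertices have zero error. Hence $\Ee\,\overline\Psi^{(\ell)}\le\psi(k+1,t,\ell)$. Let $C_1$ be the constant in Lemma~\ref{lem:contract}, and choose an integer $S\ge320C_1$. For $r\ge1$, Lemmas~\ref{lem:contract} and~\ref{lem:multi} give
\begin{align*}
\psi(k,t,r)\le{}&\frac18\psi(k+1,t,r-1)+\frac1{16}\sum_{\ell=0}^{r-1}4^{-(r-1-\ell)}\psi(k+1,t,\ell)\\
&+4^{-r}+C_1\Bigl(T(n-k-1,t)+\frac1n\Bigr).
\end{align*}
For $0\le r\le r_\star$, define
\[
\alpha_r:=\max_{0\le k\le r_\star-r}\ \sum_{t=0}^{n-k-1}\psi(k,t,r).
\]
If $k\le r_\star-r$ and $\ell<r$, then $k+1\le r_\star-\ell$. Summing over $t$ and applying Lemma~\ref{lem:pin}, we obtain
\begin{equation}\label{eq:rec}
\alpha_r\le\frac18\alpha_{r-1}+\frac1{16}\sum_{\ell=0}^{r-1}4^{-(r-1-\ell)}\alpha_\ell+n4^{-r}+C_2.
\end{equation}

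Let $C_3:=\max\{(q+1)\log q,\,2C_2\}$. We show by induction that $\alpha_r\le C_3(1+n2^{-r})$. At level zero the message is uniform, so $\Psi\le(q+1)K\le(q+1)\log q$, and the claim holds. For $r\ge1$, the first term of~\eqref{eq:rec} is at most $\frac14C_3(1+n2^{-r})$. The second is at most
\[
\frac{C_3}{16}\sum_{i\ge0}4^{-i}\bigl(1+n2^{-(r-1-i)}\bigr)=\frac{C_3}{16}\Bigl(\frac43+4n2^{-r}\Bigr)\le\frac14C_3(1+n2^{-r}).
\]
The last two terms sum to at most $\frac12C_3(1+n2^{-r})$. This completes the induction, and shows that $\alpha_{r_\star}\le2C_3$.

Given $G$, the planted coloring has law $\pi_G$, and it is independent of $\omega$. The chain rule for KL divergence therefore gives
\[
\Ee_\pl\Ee_\omega K(\pi_G,Q_{G,\omega})=\sum_{t=0}^{n-1}\Ee\,K\Bigl(\Pp_\pl(\sigma_{t+1}=\cdot\mid G,\sigma_{[t]}),\ \Msg(G,\sigma_{[t]},t+1,r_\star)\Bigr).
\]
Since $K\le64\log q\cdot\Psi$, the right side is at most $64\alpha_{r_\star}\log q\le128C_3\log q$. \qed

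\subsection{Proof of Lemma~\ref{lem:time}}\label{app:time}

We count repeated requests for a message as separate calls. The calls made by Algorithm~\ref{alg:msg} are determined by the graph and the seed, except that a call at a pinned vertex returns at once. It therefore suffices to count calls when no vertex is pinned.

Let $F(r)$ be the largest expected number of calls generated at a fixed vertex of $G(n',d/n)$, over all $n'\le n$ and all levels at most $r$. Then $F(0)=1$. The edges at $v$ and the vertices $J(\ell,i)$ are independent of $H-v$ and of the seeds of the recursive calls. Hence
\[
F(r)\le1+dF(r-1)+2S\sum_{\ell=0}^{r-1}4^{r-1-\ell}F(\ell).
\]
Suppose $F(\ell)\le B^\ell$ for all $\ell<r$. Since $B\ge8$, the right side is at most $(1+d+4S)B^{r-1}\le B^r$. Thus $F(r_\star)\le B^{r_\star}$, and Algorithm~\ref{alg:proposal} starts $n$ such recursions. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

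Algorithm~\ref{alg:main} makes at most $n^3B^{r_\star}=n^{O(1)}$ calls to $\Msg$, and it spends polynomial time between successive calls. The number $W$ is given explicitly by~\eqref{eq:W}. By~\eqref{eq:accept}, an improper coloring is never accepted. This proves (i).

For (ii), first ignore the limit on the number of calls. By Theorem~\ref{thm:kl}, the conclusion of Lemma~\ref{lem:transfer} holds with probability $1-o(1)$. For such a graph, Lemma~\ref{lem:filter} shows that each trial is accepted with probability at least $\frac12n^{-4/5}$. The trials are independent given $G$, so all $n$ of them are rejected with probability at most $\exp(-n^{1/5}/2)$. Otherwise, the output has law $\widetilde\mu_G$, which is within $\frac14(\log n)^{-1/2}$ of $\mu_G$.

By Lemma~\ref{lem:time}, the expected number of calls in $n$ trials is at most $n^2B^{r_\star}$. The limit is thus exceeded with probability at most $1/n$, over both the graph and the algorithm. By Markov's inequality, with probability at least $1-n^{-1/2}$ over $G$, the conditional probability of exceeding it is at most $n^{-1/2}$. Hence, with probability $1-o(1)$,
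\[
\|\widehat\mu_G-\mu_G\|_\TV\le\tfrac14(\log n)^{-1/2}+\exp(-n^{1/5}/2)+n^{-1/2}\le(\log n)^{-1/2}.
\]
Finally, the function $(q-1)(\log q-2\log\log q-12)$ is increasing for large $q$, and at $q=(1+\epsilon)d/\log d$ it equals $(1+\epsilon-o(1))d$ as $d\to\infty$. This gives the last assertion of the theorem. \qed

\end{document}
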